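\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tbz}{\triangle_\lambda}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Calder\'on Commutators and the Cauchy Integral\\ in the Bessel Setting and for General Diffusion Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
{\bf Abstract:} Let $L=\nabla^*\nabla$ be a symmetric diffusion operator, such as the Bessel operator $\tbz$ or the Laplacian of an arbitrary weighted Riemannian manifold. We prove that the norm of $[\sqrt L,b]$ on $L^p$, $1<p<\infty$, is comparable to $\|\nabla b\|_\infty$. We also prove for $L$ the theorem of Coifman, McIntosh and Meyer on higher commutators and Cauchy integrals. No doubling condition, Poincar\'e inequality, curvature bound or heat kernel estimate is assumed, and the constants do not depend on $L$. In particular they are independent of the Bessel parameter and of the dimension.
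\end{minipage}
\end{center}

\section{Introduction and Statement of Main Results}

\subsection{Background}

Muckenhoupt and Stein \cite{MS} showed that much of the theory of conjugate functions survives for the Bessel operator
$$\tbz=-\frac{d^2}{dx^2}-\frac{2\lambda}{x}\frac d{dx},\qquad\lambda>0,$$
on $\R_+$ with the measure $dm_\lambda=x^{2\lambda}dx$. The commutators of its Riesz transform $R_{\tbz}=\frac d{dx}\tbz^{-1/2}$ have been studied by real variable methods. Duong, Li, Wick and Yang \cite{DLWY} proved that they characterize BMO. Betancor, Duong, Lee, Li and Wick \cite{BDLLW} showed, for $0<\beta<1$, that $[b,R_{\tbz}]$ maps $L^p$ into the Triebel--Lizorkin space $\dot F^{\beta,\infty}_{\lambda,p}$ exactly when $b$ is H\"older continuous of order $\beta$. So the commutator gains as much smoothness as the symbol has. Their proof sums a series of kernel estimates which diverges at $\beta=1$, and it depends on $\lambda$ through the doubling constant of $m_\lambda$.

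On $\R^n$ the endpoint $\beta=1$ is Calder\'on's theorem \cite{Ca}: $[\sqrt{-\Delta},b]$ is bounded on $L^p$ when $b$ is Lipschitz. This commutator is the first term in the expansion of the Cauchy integral on a Lipschitz graph, whose boundedness is due to Coifman, McIntosh and Meyer \cite{CMM}; see \cite{CDM} for general smooth kernels. These results suggest three questions.

\smallskip
\noindent{\bf Question 1}: Does Calder\'on's theorem hold for $\tbz$, uniformly in $\lambda$?

\smallskip
The parameter $2\lambda+1$ plays the role of a dimension, so this asks for a dimension-free estimate.

\smallskip
\noindent{\bf Question 2}: What must be assumed about a diffusion operator $L$ for $[\sqrt L,b]$ to be bounded whenever $b$ is Lipschitz?

\smallskip
The closest earlier results concern uniformly elliptic operators on $\R^n$ (Chen, Ding and Hofmann \cite{CDH}, who also allow complex coefficients), compact contact manifolds (Gimperlein and Goffeng \cite{GG}), and stratified Lie groups (Chen, Gong, Li, McDonald and Zanin \cite{CGLMZ}). All these spaces are doubling and carry a Poincar\'e inequality. The $T(1)$ theorems that one would apply \cite{DJ,NTV,Be} need doubling or pointwise kernel bounds. Operator theory alone does not give the estimate either: McIntosh \cite{Mc} showed that for self-adjoint $D$ the boundedness of $[D,B]$ does not imply that of $[|D|,B]$.

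\smallskip
\noindent{\bf Question 3}: What must be assumed for the higher commutators and the Cauchy integral?

\smallskip
We show that symmetry and the chain rule suffice in all three questions.

\subsection{Main results}

Let $\mu$ be a $\sigma$-finite Borel measure on a Polish space $X$, and let $\mathcal H$ be a real separable Hilbert space. We write $L^p=L^p(X,\mu)$.

\begin{defn}\label{def:L}
A \emph{gradient} is a closed linear operator $\nabla:V\to L^2(X;\mathcal H)$, with $V$ dense in real $L^2$, that obeys the chain rule: if $u=(u_1,\dots,u_k)\in V^k$, and $\Phi\in C^1(\R^k)$ has bounded first derivatives and $\Phi(0)=0$, then
$$\Phi(u)\in V,\qquad \nabla\Phi(u)=\sum_l\partial_l\Phi(u)\,\nabla u_l .$$
We call $L=\nabla^*\nabla$ a \emph{diffusion operator}. Both $\nabla$ and $L$ are extended linearly to complex functions.
\end{defn}

\begin{defn}
A real measurable function $b$ belongs to $\Lip$ if there is $\nabla b\in L^\infty(X;\mathcal H)$ such that $e^{isb}u\in V$ and $\nabla(e^{isb}u)=e^{isb}(\nabla u+isu\nabla b)$ for all $u\in V$ and $s\in\R$.
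\end{defn}

The Bessel operator corresponds to $\mu=m_\lambda$, $\nabla=d/dx$ and $V=\{u\in L^2:u'\in L^2\}$. Another example is the Dirichlet or Neumann Laplacian on any open subset of any weighted Riemannian manifold, with gradients written in a measurable orthonormal frame. In these examples $\Lip$ contains every locally Lipschitz function with bounded gradient. The definition also covers sub-Laplacians, real symmetric elliptic operators with measurable coefficients on arbitrary open sets, and the Ornstein--Uhlenbeck operator on Wiener space.

We use the bilinear pairing $\la f,g\ra=\int fg\,d\mu$. The commutator is understood as the form
$$\la[\sqrt L,b]f,g\ra:=\la bf,\sqrt Lg\ra-\la\sqrt Lf,bg\ra,\qquad f,g\in V\cap L^1\cap L^\infty,\quad bf,bg\in L^2 .$$
Throughout the paper, $c_p$ and $C_p$ are positive constants that depend on $p$ only.

\begin{thm}\label{thm1}
Let $L$ be a diffusion operator, $1<p<\infty$, and $b\in L^\infty$ real. The following conditions are equivalent:
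\begin{itemize}
\item[\rm(a)] $b\in\Lip$;
\item[\rm(b)] $[\sqrt L,b]$ is bounded on $L^p$.
\end{itemize}
Moreover,
$$\|\nabla b\|_\infty\le\|[\sqrt L,b]\|_{L^p\to L^p}\le C_p\|\nabla b\|_\infty ,$$
and the upper bound holds for unbounded $b\in\Lip$ as well.
\end{thm}

This settles {\bf Questions 1} and {\bf 2}. The theorem holds for every $p$, although the Riesz transform $\nabla L^{-1/2}$ can be unbounded for large $p$ \cite{CD}.

For the second result, let $p_t(x,dy)$ be the transition kernel of $e^{-tL}$. For an odd function $F$ and $0<\varepsilon<R<\infty$, set
$$T_{F,b}^{\varepsilon,R}f(x)=\int_\varepsilon^R\int_XF\Big(\frac{b(x)-b(y)}t\Big)f(y)\,p_{t^2}(x,dy)\,\frac{dt}t .$$

\begin{thm}\label{thm2}
There is an absolute constant $N\in\mathbb N$ such that the following hold for every diffusion operator, every $1<p<\infty$ and all $\varepsilon,R$.
\begin{itemize}
\item[\rm(a)] If $b\in\Lip$, $\|\nabla b\|_\infty\le1$, and $F\in C^N(\R)$ is odd, then
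$$\|T^{\varepsilon,R}_{F,b}\|_{L^p\to L^p}\le C_p\max_{0\le l\le N}\sup_{s\in\R}e^{-c_ps^2}|F^{(l)}(s)| .$$
\item[\rm(b)] If $b\in\Lip^m$ and $F$ is an odd Schwartz function on $\R^m$, then
$$\|T^{\varepsilon,R}_{F,b}\|_{L^p\to L^p}\le C_p\int_{\R^m}|\widehat F(\xi)|\big(1+\|\nabla(\xi\cdot b)\|_\infty\big)^N\frac{d\xi}{(2\pi)^m}.$$
\end{itemize}
Whenever the right side is finite, $T^{\varepsilon,R}_{F,b}$ has a limit $T_{F,b}$ in the weak operator topology of $L^p$ as $\varepsilon\to0$ and $R\to\infty$.
\end{thm}

This settles {\bf Question 3}. For $F(s)=s^k$ with $k$ odd, part (a) gives the bound $(C_p\sqrt k)^k$. On $\R^n$ this operator is a multiple of the $k$th Calder\'on commutator, with kernel $(b(x)-b(y))^k|x-y|^{-n-k}$. On $\R$, the choice $b(x)=(x,a(x))$ and $F(s)=(s_1-is_2)e^{-s_1^2/4-s_2^2/2}$ in (b) gives the Cauchy kernel
$$\frac{(4\pi)^{-1/2}}{x-y+i(a(x)-a(y))}.$$
For general $L$, the choice
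\begin{equation}\label{layer}
F(s)=(4\pi)^{-1/2}se^{-s^2/4}
\end{equation}
gives, up to sign, the vertical derivative of the single layer potential of $L-\partial_s^2$ on the graph of $b$ in $X\times\R$. For $L=\tbz$ this is the potential of the singular Laplace equation of \cite{MS}.

To our knowledge both theorems are new already for $p=2$ on a general complete Riemannian manifold. We record two consequences. The first is the gain of a full derivative for the commutator studied in \cite{BDLLW}.

\begin{cor}\label{cor1}
Let $\lambda>0$, $1<p<\infty$, and let $b$ be real and Lipschitz on $\R_+$. For $f\in C_c^\infty(\R_+)$, with norms in $L^p(\R_+,dm_\lambda)$,
$$\Big\|\Big(\frac d{dx}+\frac{2\lambda}x\Big)[b,R_{\tbz}]f\Big\|_p\le\|b'\|_\infty\big(C_p\|f\|_p+\|R_{\tbz}f\|_p\big).$$
\end{cor}

\begin{cor}\label{cor2}
Let $\Sigma\subset\R^{n+1}$ be the graph of a $K$-Lipschitz function on $\R^n$. The vector Riesz transform
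$$R_\Sigma f(Z)=\frac1{|\mathbb S^n|}\,{\rm p.v.}\!\int_\Sigma\frac{Z-Z'}{|Z-Z'|^{n+1}}f(Z')\,dS(Z')$$
maps $L^2(\Sigma)$ to $L^2(\Sigma;\R^{n+1})$ with norm at most $C(1+K)^{N+2}$, where $C$ is absolute.
\end{cor}

The proof has four steps.
\begin{enumerate}
\item We prove a Carleson embedding theorem in which testing on balls is replaced by testing on functions of finite energy.
\item At each scale, an obstacle problem replaces $\nabla b$ by an almost divergence free field. The errors satisfy our Carleson condition. This takes the place of Dorronsoro's affine approximation \cite{Do}.
\item On slowly varying functions, $e^{-izb/t}t^2Le^{izb/t}$ then acts as multiplication by $z^2$ times an effective diffusivity. This multiplier is even in $z$, so it cancels when $F$ is odd.
\item A nonlinear substitution carries the $L^2$ estimate to $L^p$.
\end{enumerate}
Several ingredients come from elsewhere. Conjugating $L$ by exponentials is Davies' method \cite{Da}. The third step follows the pattern of the central limit theorem for reversible processes \cite{KV}. An obstacle problem was recently used in place of the Calder\'on--Zygmund decomposition by Ouyang, Spector and Stockdale \cite{OSS}. The convex function in Section \ref{s5} is a variant of the Bellman function of Nazarov and Treil \cite{NT}, which was applied to general semigroups in \cite{CaDr}.

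Section \ref{s2} contains the preliminaries and the embedding theorem. Section \ref{s3} constructs the approximation. Sections \ref{s4} and \ref{s5} give the estimates on $L^2$ and on $L^p$, and Section \ref{s6} deduces the results stated above.

\section{Preliminaries}\label{s2}

\subsection{The Gradient and the Semigroup}

A norm without subscript is an $L^2$ norm, and integrals are taken against $\mu$. The dot product of $\mathcal H$ is extended bilinearly. The constants $C$, and those implied by $\ls$, are absolute.

By the chain rule, $V_b:=V\cap L^\infty$ is dense in $V$ and is an algebra on which the Leibniz rule holds. Suppose that $\Psi:\R^2\to\R$ vanishes at $0$ and is $1$-Lipschitz in each variable. Mollification and the closedness of $\nabla$ give, for real $u,v\in V$,
\begin{equation}\label{contr}
\Psi(u,v)\in V,\qquad\|\nabla\Psi(u,v)\|\le\|\nabla u\|+\|\nabla v\|.
\end{equation}
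By the Beurling--Deny criteria \cite[Chapter 2]{Ou}, $e^{-tL}$ is therefore a positive contraction on every $L^p$. It is given by a kernel $p_t(x,dy)$ of mass at most one, and $p_t(x,dy)\mu(dx)$ is symmetric. Stein's maximal theorem for symmetric contraction semigroups \cite[Chapter III]{St} states that
\begin{equation}\label{stein}
\Big\|\sup_{t>0}|e^{-tL}f|\Big\|_p\le C_p\|f\|_p,\qquad1<p<\infty .
\end{equation}

\subsection{Slowly Varying Sequences}

Fix $t_0>0$ and an integer $J\ge0$; no constant will depend on them. For $j\in\mathbb Z$ put
$$\kappa=2^{-1/2},\quad t_j=\kappa^{-j}t_0,\quad D_j=t_j\nabla,\quad P_j=e^{-t_j^2L},\quad\Omega_j=(I-P_j)^{1/2},$$
and $\|h\|_{(j)}^2=\|h\|^2+\|D_jh\|^2$. Then $P_{j+1}=P_j^2$, and the spectral theorem gives
\begin{equation}\label{spec}
\max\big(\|h-P_jh\|,\|D_jP_jh\|\big)\le\|\Omega_jh\|\le\min\big(\|h\|,\|D_jh\|\big).
\end{equation}

A \emph{sequence} is a family $u=(u_j)_{j=0}^J$ of complex functions in $L^2\cap L^\infty$. It is \emph{regular} if all $u_j\in V_b$. With $u^*=\max_j|u_j|$, define
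\begin{align*}
\|u\|_\cS^2&=\|u^*\|^2+\sum_{j=0}^J\|\Omega_ju_j\|^2+\sum_{j=1}^J\|u_j-u_{j-1}\|^2,\\
\|u\|_\cR^2&=\|u^*\|^2+\sum_{j=0}^J\|D_ju_j\|^2+\sum_{j=1}^J\|u_j-u_{j-1}\|^2\qquad(u\text{ regular}).
\end{align*}
For every sequence $u$, the sequence $u_j^\circ:=P_ju_j$ is regular and $|u_j^\circ|\le P_ju^*$. Hence \eqref{stein} and \eqref{spec} give
\begin{equation}\label{reg}
\|u^\circ\|_\cR^2+\sum_j\|u_j-u_j^\circ\|^2\ls\|u\|_\cS^2 .
\end{equation}

\subsection{A Carleson Embedding Theorem}

\begin{lem}\label{carleson}
Let $\gamma_0,\dots,\gamma_J$ be positive linear functionals on $V_b$. Suppose that
\begin{equation}\label{car}
\sum_{j=0}^k\gamma_j(h^2)\le K\|h\|_{(k)}^2\qquad\text{for all real }h\in V_b\text{ and }0\le k\le J .
\end{equation}
Then every regular sequence satisfies
$$\sum_j\gamma_j(|u_j|^2)\ls K\Big(\|u^*\|^2+\sum_j\|D_ju_j\|^2\Big).$$
\end{lem}

\begin{proof}
We may take $u$ real. Set $U_{J+1}=0$ and, for $k=J,\dots,0$,
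$$d_k=(|u_k|-U_{k+1})_+,\qquad U_k=(U_{k+1}^2+d_k^2)^{1/2}.$$
Then $U_j^2=\sum_{k\ge j}d_k^2$. Since $U_{k+1}+d_k=\max(U_{k+1},|u_k|)$, we have $|u_k|\le\sqrt2\,U_k$ and $U_0\le u^*$.

The function $(x^2+(|y|-|x|)_+^2)^{1/2}$ is $1$-Lipschitz in each variable. Indeed, with $d=(|y|-|x|)_+$, its partial derivatives have moduli $\big||x|-d\big|/\sqrt{x^2+d^2}$ and $d/\sqrt{x^2+d^2}$. By \eqref{contr} and induction, $U_k,d_k\in V_b$, and both $\|\nabla U_k\|$ and $\|\nabla d_k\|$ are at most $\sum_{l\ge k}\|\nabla u_l\|$. Thus $\|D_kd_k\|\le\sum_{l\ge k}\kappa^{l-k}\|D_lu_l\|$, and Young's inequality gives $\sum_k\|D_kd_k\|^2\ls\sum_l\|D_lu_l\|^2$. Finally,
\[\sum_j\gamma_j(u_j^2)\le2\sum_k\sum_{j\le k}\gamma_j(d_k^2)\le2K\Big(\|U_0\|^2+\sum_k\|D_kd_k\|^2\Big).\qedhere\]
\end{proof}

\section{Approximation of a Bounded Vector Field}\label{s3}

In this section $A\in L^2(X;\mathcal H)$ is real and $|A|\le1$. Functions are real until Proposition \ref{summary}.

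For $j\ge0$, let $\theta_j$ minimize
$$\|A-D_j\theta\|^2+\|\theta\|^2$$
over the closed convex set $\{\theta\in V:|\theta|\le1\}$. Put $\theta_j=0$ for $j<0$, and $A_j=A-D_j\theta_j$ for all $j$. For $j\ge0$ define
$$N_j(w)=\int(A_j\cdot D_jw-\theta_jw),\qquad\nu_j(\rho)=N_j(\rho\theta_j)\qquad(w\in V,\ \rho\in V_b).$$
Minimality says that $N_j(\theta-\theta_j)\le0$ whenever $\theta\in V$ and $|\theta|\le1$. If $w,\rho\in V_b$ and $|w|\le\rho$, then $\theta=(1-s\rho)\theta_j\pm sw$ is admissible for small $s>0$. Therefore
\begin{equation}\label{VI}
|N_j(w)|\le\nu_j(\rho)\qquad\text{whenever }|w|\le\rho .
\end{equation}
In particular $\nu_j$ is a positive functional, and so is
$$\gamma_j(\rho):=\int\rho\big(|A_j-A_{j-1}|^2+\theta_j^2\big)+\nu_j(\rho).$$
We put $\gamma_j=0$ for $j<0$.

\begin{lem}\label{obstacle}
The functionals $\gamma_j$ satisfy \eqref{car} with an absolute constant, and
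\begin{equation}\label{formb}
\|hA_k\|\le\|h\|+32\|D_kh\|,\qquad h\in V .
\end{equation}
\end{lem}

\begin{proof}
Let $\delta_j=\theta_j-\kappa\theta_{j-1}$, so that $|\delta_j|\le2$ and $D_j\delta_j=A_{j-1}-A_j$. Expanding $N_j(\rho\delta_j)$ by the Leibniz rule gives, for $\rho\in V_b$ and $j\ge0$,
\begin{equation}\label{energy}
\int\rho\big(|A_{j-1}|^2-|A_j|^2\big)=\int\rho\big(|A_j-A_{j-1}|^2+2\theta_j\delta_j\big)+2N_j(\rho\delta_j)-2\int\delta_jA_j\cdot D_j\rho .
\end{equation}
Take $\rho=h^2$ with $h\in V_b$. By \eqref{VI}, $N_j(\rho\delta_j)\ge(1-\kappa)\nu_j(\rho)$. Also $\sum_{j\le k}\theta_j\delta_j\ge(1-\kappa)\sum_{j\le k}\theta_j^2$ pointwise. Since $2(1-\kappa)>\frac12$ and $\sum_{j\le k}t_j\le4t_k$, summing \eqref{energy} over $0\le j\le k$ yields
$$\|hA_k\|^2+\frac12\sum_{j\le k}\gamma_j(h^2)\le\|h\|^2+32\|D_kh\|\,a_k,\qquad a_k:=\max_{0\le j\le k}\|hA_j\|<\infty .$$
The right side increases with $k$, so $a_k^2\le\|h\|^2+32\|D_kh\|a_k$. Hence $a_k\le\|h\|+32\|D_kh\|$, and both assertions follow for $h\in V_b$. Density and Fatou's lemma extend \eqref{formb} to $V$.
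\end{proof}

Next we average $|A_j|^2$ at scale $t_j$. For $j\ge0$, let $\chi_j$ minimize $\int q_j(\chi)$ over $V$, where
$$q_j(\chi)=|D_j\chi|^2+\chi^2+|A_j|^2(1-\chi)^2 .$$
The functional is continuous by \eqref{formb}, and it is coercive and strictly convex. Truncation to $[0,1]$ does not increase it, so $0\le\chi_j\le1$. Its Euler--Lagrange equation is
\begin{equation}\label{EL}
\int(D_j\chi_j\cdot D_jw+\chi_jw)=\int|A_j|^2(1-\chi_j)w,\qquad w\in V .
\end{equation}
Put $\chi_{-1}=0$ and $\gamma_j'(\rho)=\int\rho\big(|D_j\chi_j|^2+|\chi_j-\chi_{j-1}|^2\big)$.

\begin{lem}\label{chi}
The functionals $\gamma_j'$ satisfy \eqref{car} with an absolute constant.
\end{lem}

\begin{proof}
Fix $h\in V_b$ and let $Q_j=\int h^2q_j(\chi_j)$. Let $\chi\in V$ with $0\le\chi\le1$. Expand $q_j$ around $\chi_j$ and use \eqref{EL} with $w=h^2(\chi-\chi_j)$. This gives
\begin{equation}\label{comp}
\int h^2q_j(\chi)\ge Q_j+\|h(\chi-\chi_j)\|^2-4\|D_jh\|\,Q_j^{1/2}.
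\end{equation}
The choice $\chi=0$ and \eqref{formb} show that $Q_j\ls\|h\|_{(j)}^2$. Note also that $\gamma_0'(h^2)\le Q_0$.

For $j\ge1$, use \eqref{comp} at level $j-1$ with $\chi=\chi_j$. Since $|D_{j-1}\chi_j|^2=\frac12|D_j\chi_j|^2$, we obtain, with $\rho=h^2(1-\chi_j)^2$,
$$\tfrac12\gamma_j'(h^2)\le Q_j-Q_{j-1}+\int\rho\big(|A_{j-1}|^2-|A_j|^2\big)+C\|D_jh\|\,\|h\|_{(j)} .$$
Write $r_j=\gamma_j(h^2)+\gamma_{j-1}(h^2)+\|D_jh\|\,\|h\|_{(j)}$. We have $0\le\rho\le h^2$ and $|D_j\rho|\le2|hD_jh|+2h^2|D_j\chi_j|$. By \eqref{energy}, \eqref{VI} and \eqref{formb}, the integral above is therefore at most
$$Cr_j+4\|h\delta_jA_j\|\,\|hD_j\chi_j\| .$$
Moreover $\|h\delta_jA_j\|^2\ls\|h\delta_j\|_{(j)}^2\ls r_j$, by \eqref{formb} and the formula for $D_j\delta_j$. Absorbing the factor $\|hD_j\chi_j\|$, we get
$$\tfrac14\gamma_j'(h^2)\le Q_j-Q_{j-1}+Cr_j .$$
Now sum over $1\le j\le k$. Lemma \ref{obstacle} and the geometric growth of $t_j$ give $\sum_{j\le k}r_j\ls\|h\|_{(k)}^2$.
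\end{proof}

Fix a smooth $\psi:[0,1]\to[0,1]$ equal to $0$ on $[0,\frac34]$ and to $1$ on $[\frac78,1]$. Let $\omega(s)=(1-\psi(s))/(1-s)$, which is smooth on $[0,1]$. The effective diffusivity is
$$\sigma_j=\chi_j\,\omega(\chi_j),\qquad0\le\sigma_j\le8 .$$
All errors will be measured by the quantity
$$[u]_j^2=\|D_ju\|^2+\gamma_j(|u|^2)+\gamma_j'(|u|^2),\qquad u\in V_b .$$

\begin{prop}\label{summary}
For complex $u,w\in V_b$ and $0\le j\le J$,
\begin{equation}\label{small}
\Big|\int uA_j\cdot D_jw\Big|+\Big|\int\big(|A_j|^2-\sigma_j\big)uw\Big|\ls[u]_j\,\|w\|_{(j)} .
\end{equation}
For regular sequences $u,v$ and $m\in C^1[0,1]$,
\begin{gather}
\sum_j[u_j]_j^2\ls\|u\|_\cR^2,\qquad\big\|(m(\chi_j)u_j)_j\big\|_\cR\ls\|m\|_{C^1}\|u\|_\cR,\label{emb}\\
\Big|\sum_j\int v_jA_j\cdot D_ju_j\Big|\ls\|u\|_\cR\|v\|_\cR .\label{first}
\end{gather}
\end{prop}

\begin{proof}
In \eqref{small} we may take $u,w$ real. We have
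$$\int uA_j\cdot D_jw=N_j(uw)+\int\theta_juw-\int wA_j\cdot D_ju .$$
Apply \eqref{VI} with $\rho=(su^2+s^{-1}w^2)/2$ and optimize in $s>0$. With Lemma \ref{obstacle} this gives
$$|N_j(uw)|\le\nu_j(u^2)^{1/2}\nu_j(w^2)^{1/2}\ls[u]_j\|w\|_{(j)} .$$
The other two terms obey the same bound, by Cauchy--Schwarz and \eqref{formb}.

For the second integral in \eqref{small}, let $h=\psi(\chi_j)u$. Then $\|D_jh\|\ls[u]_j$, and $\chi_j\ge\frac34$ wherever $h\ne0$. Testing \eqref{EL} with $h^2$ and using \eqref{formb}, we find
$$\tfrac34\|h\|^2\le\tfrac14\|hA_j\|^2+2\|hD_j\chi_j\|\,\|D_jh\|\le\tfrac12\|h\|^2+C[u]_j^2 .$$
Thus $\|h\|_{(j)}\ls[u]_j$. Testing \eqref{EL} with $\omega(\chi_j)uw$ gives
$$\int\big(|A_j|^2-\sigma_j\big)uw=\int|A_j|^2hw+\int D_j\chi_j\cdot D_j\big(\omega(\chi_j)uw\big).$$
The first term is $\ls\|h\|_{(j)}\|w\|_{(j)}$ by \eqref{formb}. The second is $\ls[u]_j(\|D_jw\|+\|wD_j\chi_j\|)$, and $\|wD_j\chi_j\|\ls\|w\|_{(j)}$ by Lemma \ref{chi}. This proves \eqref{small}.

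The first estimate in \eqref{emb} follows from Lemmas \ref{carleson}, \ref{obstacle} and \ref{chi}. The second follows from the first, because $[u_j]_j$ controls both $\|u_jD_j\chi_j\|$ and $\|u_j(\chi_j-\chi_{j-1})\|$.

Finally, let $I_j=\int v_jA_j\cdot D_ju_j$. By \eqref{formb}, each $|I_j|\ls\|u\|_\cR\|v\|_\cR$. For $j\ge1$,
\begin{align*}
\kappa I_j-I_{j-1}&=\kappa\int v_jA_j\cdot D_j(u_j-u_{j-1})+\int v_j(A_j-A_{j-1})\cdot D_{j-1}u_{j-1}\\
&\quad+\int(v_j-v_{j-1})A_{j-1}\cdot D_{j-1}u_{j-1}.
\end{align*}
By \eqref{small} and \eqref{formb},
$$|\kappa I_j-I_{j-1}|\ls[v_j]_j\|u_j-u_{j-1}\|_{(j)}+\big([v_j]_j+\|v_j-v_{j-1}\|_{(j)}\big)\|D_{j-1}u_{j-1}\| .$$
The sum of the right side is $\ls\|u\|_\cR\|v\|_\cR$ by \eqref{emb}. Since
$$\sum_{j=1}^J(\kappa I_j-I_{j-1})=(\kappa-1)\sum_{j=0}^JI_j-\kappa I_0+I_J,$$
estimate \eqref{first} follows.
\end{proof}

\section{Estimates on $L^2$}\label{s4}

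In this section and the next, $b\in\Lip$ and $\|\nabla b\|_\infty\le1$. For $z=\xi+i\eta\in\mathbb C$ define
$$U_t(z)f(x)=\int e^{iz(b(y)-b(x))/t}f(y)\,p_{t^2}(x,dy),\qquad S_t(z)=\frac{U_t(-z)-U_t(z)}{2i}.$$
Thus $S_t(z)$ is antisymmetric, with kernel $\sin\big(z(b(x)-b(y))/t\big)\,p_{t^2}(x,dy)$. We write $\Lambda(z)$ for any quantity of the form $C(1+|z|)^Ce^{C\eta^2}$.

\begin{prop}\label{core}
The integral defining $U_t(z)f$ converges absolutely a.e. for $f\in L^2$, and $\|U_t(z)\|_{L^2\to L^2}\le e^{\eta^2}$. For all sequences $u,v$ and integers $n\ge0$,
\begin{align}
\Big|\sum_j\la S_{t_j}(z)u_j,v_j\ra\Big|&\le\Lambda(z)\|u\|_\cS\|v\|_\cS,\label{I}\\
\Big(\sum_j\|\Omega_{j-n}S_{t_j}(z)u_j\|^2\Big)^{1/2}&\le\Lambda(z)(n+1)\kappa^n\|u\|_\cS .\label{II}
\end{align}
\end{prop}

\begin{proof}
\emph{Step 1: reduction to resolvents.} Give $V$ the norm $\|\cdot\|_{(j)}$. For any real field $A$ with $|A|\le1$, define $H_j(z):V\to V^*$ by
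$$\la H_j(z)h,w\ra=\int(D_jh+izhA)\cdot(D_jw-izwA).$$
Its transpose is $H_j(-z)$. With $Y=D_jh+i\xi hA$ we have
$${\rm Re}\la H_j(z)h,\bar h\ra=\|Y\|^2-\eta^2\|hA\|^2,\qquad|{\rm Im}\la H_j(z)h,\bar h\ra|\le2|\eta|\,\|Y\|\,\|h\| .$$
So the numerical range of $H_j(z)$ lies in the sector $\{\zeta:{\rm Re}\,\zeta-|{\rm Im}\,\zeta|\ge-16\eta^2\}$. This sector also contains $z^2s$ for $0\le s\le8$. It is at distance at least $1$ from the contour
$$\Gamma=\{\zeta:{\rm Re}\,\zeta-|{\rm Im}\,\zeta|=-16\eta^2-2\}.$$
For $\zeta\in\Gamma$ it follows that $\|h\|^2\le|\la(H_j(z)-\zeta)h,\bar h\ra|$, and then that
$$\|h\|_{(j)}^2\le(3+2|\zeta|+2|z|^2)\,|\la(H_j(z)-\zeta)h,\bar h\ra| .$$
Write $M$ for any quantity of the form $C(1+|z|+|\zeta|)^Ce^{C|\eta|}$. By the Lax--Milgram lemma, $G_j(z):=(H_j(z)-\zeta)^{-1}$ maps $V^*$ to $V$ with norm at most $M$. By the theory of sectorial forms \cite[Chapter 1]{Ou}, with $\Gamma$ suitably oriented,
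\begin{equation}\label{cauchy}
e^{-H_j(z)}=\frac1{2\pi i}\int_\Gamma e^{-\zeta}G_j(z)\,d\zeta,\qquad\|e^{-H_j(z)}\|_{L^2\to L^2}\le e^{\eta^2}.
\end{equation}
One contour serves for all $z$ in a bounded set, so $e^{-H_j(z)}$ is entire in $z$.

Suppose $A=\nabla b$. For real $z$ we have $H_j(z)=e^{-izb/t_j}t_j^2Le^{izb/t_j}$, so $e^{-H_j(z)}=U_{t_j}(z)$. For nonnegative $f,g\in L^2$, the function $\la U_{t_j}(z)f,g\ra$ of $z\in\R$ is the Fourier transform of a finite positive measure. Since it has an entire extension, the measure has all exponential moments and the extension is given by the same integral. Hence $e^{-H_j(z)}=U_{t_j}(z)$ for all $z$. As $t_0$ is arbitrary, this proves the first assertion.

We have $\int_\Gamma|e^{-\zeta}|M\,|d\zeta|\le\Lambda(z)$. It therefore suffices to prove, for $\zeta\in\Gamma$, that
\begin{align}
\Big|\sum_j\la(G_j(z)-G_j(-z))u_j,v_j\ra\Big|&\le M\|u\|_\cS\|v\|_\cS,\label{I'}\\
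\Big(\sum_j\|\Omega_{j-n}G_j(z)u_j\|^2\Big)^{1/2}&\le M(n+1)\kappa^n\|u\|_\cS .\label{II'}
\end{align}
Replace $A$ by $A\mathbf 1_{X_l}$, where $X_l\uparrow X$ and $\mu(X_l)<\infty$. As $l\to\infty$, the corresponding operators $H_j(z):V\to V^*$ converge strongly, and so do the uniformly bounded inverses $G_j(z)$. The sums are finite, so we may assume $A\in L^2$ and use Section \ref{s3}. We also assume $\|u\|_\cS=\|v\|_\cS=1$.

\smallskip
\emph{Step 2: comparison with a multiplier.} Since $|\theta_j|\le1$ and $D_j\theta_j=A-A_j$, estimate \eqref{formb} shows that multiplication by $e^{\pm iz\theta_j}$ has norm at most $M$ on $V$ and on $V^*$. The operator $\widetilde H_j(z)=e^{iz\theta_j}H_j(z)e^{-iz\theta_j}$ is given by the formula for $H_j(z)$ with $A_j$ in place of $A$. The operator $\widetilde G_j(z)=e^{iz\theta_j}G_j(z)e^{-iz\theta_j}$ is the inverse of $\widetilde H_j(z)-\zeta$. It has norm at most $M$ from $V^*$ to $V$, and its transpose is $\widetilde G_j(-z)$. Let $E_j(z)=\widetilde H_j(z)-z^2\sigma_j$, so that
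\begin{equation}\label{E}
\la E_j(z)h,w\ra=\int D_jh\cdot D_jw+iz\int A_j\cdot(hD_jw-wD_jh)+z^2\int\big(|A_j|^2-\sigma_j\big)hw .
\end{equation}
By \eqref{small}, \eqref{formb} and the density of $V_b$, we have $\|E_j(\pm z)h\|_{V^*}\le M[h]_j$ for $h\in V_b$.

Let $m_j=(z^2\sigma_j-\zeta)^{-1}$. This is even in $z$, and it has the form $m(\chi_j)$ with $\|m\|_{C^1}\le M$. Put $u_j'=m_ju_j^\circ$ and $v_j'=m_jv_j^\circ$. By \eqref{reg} and \eqref{emb}, $\|u'\|_\cR+\|v'\|_\cR\le M$. Since $(\widetilde H_j(z)-\zeta)u_j'=u_j^\circ+E_j(z)u_j'$,
\begin{equation}\label{res}
(\widetilde G_j(z)-m_j)u_j^\circ=-\widetilde G_j(z)E_j(z)u_j' .
\end{equation}
The same holds for $v$ and $-z$. Consequently
\begin{equation}\label{sq1}
\sum_j\|(\widetilde G_j(z)-m_j)u_j^\circ\|_{(j)}^2+\sum_j\|(\widetilde G_j(-z)-m_j)v_j^\circ\|_{(j)}^2\le M .
\end{equation}
Next write $e^{iz\theta_j}u_j=u_j^\circ+\alpha_j$ and $e^{-iz\theta_j}v_j=v_j^\circ+\beta_j$. Then $\|\alpha_j\|\le M(\|u_j-u_j^\circ\|+\|\theta_ju_j^\circ\|)$, and likewise for $\beta_j$. By \eqref{reg} and \eqref{emb},
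\begin{equation}\label{sq2}
\sum_j\big(\|\alpha_j\|^2+\|\beta_j\|^2\big)\le M .
\end{equation}

\smallskip
\emph{Step 3: proof of \eqref{I'}.} For numerical sequences, write $x_j\equiv y_j$ if $\sum_j|x_j-y_j|\le M$. By \eqref{res}--\eqref{sq2} and Cauchy--Schwarz,
\begin{align*}
\la G_j(z)u_j,v_j\ra-\la m_ju_j,v_j\ra&=\la(\widetilde G_j(z)-m_j)(u_j^\circ+\alpha_j),v_j^\circ+\beta_j\ra\\
&\equiv\la(\widetilde G_j(z)-m_j)u_j^\circ,v_j^\circ\ra\\
&=-\la E_j(z)u_j',\widetilde G_j(-z)v_j^\circ\ra\equiv-\la E_j(z)u_j',v_j'\ra .
\end{align*}
Subtract the same relation for $-z$. The functions $m_j,u_j',v_j'$ do not change, so only the middle term of \eqref{E} remains:
$$\la(G_j(z)-G_j(-z))u_j,v_j\ra\equiv-2iz\int A_j\cdot(u_j'D_jv_j'-v_j'D_ju_j').$$
Now \eqref{first} gives \eqref{I'}.

\smallskip
\emph{Step 4: proof of \eqref{II'}.} By \eqref{sq1} and \eqref{sq2},
$$G_j(z)u_j=e^{-iz\theta_j}u_j'+w_j,\qquad\sum_j\|w_j\|_{(j)}^2\le M .$$
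By \eqref{spec}, $\|\Omega_{j-n}w_j\|\le\kappa^n\|w_j\|_{(j)}$. For the main term let $\varphi=\theta_j-\kappa^n\theta_{j-n}$. Then $|\varphi|\le2$ and $D_j\varphi=A_{j-n}-A_j$. Using \eqref{spec} again,
\begin{align*}
\|\Omega_{j-n}(e^{-iz\theta_j}u_j')\|&\le\kappa^n\|D_j(e^{-iz\varphi}u_j')\|+\|(e^{-iz\theta_j}-e^{-iz\varphi})u_j'\|\\
&\le M\kappa^n\big(\|D_ju_j'\|+\|u_j'(A_{j-n}-A_j)\|+\|u_j'\theta_{j-n}\|\big)\\
&\le M\kappa^n\Big(\|D_ju_j'\|+\sum_{l=0}^n\gamma_{j-l}(|u_j'|^2)^{1/2}\Big).
\end{align*}
For each $l$, apply Lemma \ref{carleson} to the shifted sequence $(u'_{k+l})_k$, extended by zero. Since $\|D_ku_{k+l}'\|\le\|D_{k+l}u_{k+l}'\|$, we get $\sum_j\gamma_{j-l}(|u_j'|^2)\le M$. This proves \eqref{II'}.
\end{proof}

Now put
$$T(z)=\sum_{j=0}^JS_{t_j}(z),\qquad T_n(z)=\sum_{j=0}^JP_{j-n}S_{t_j}(z)P_{j-n}\quad(n\ge0).$$
Then $T_n(z)\to T(z)$ strongly on $L^2$ as $n\to\infty$.

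\begin{prop}\label{L2}
For every $z\in\mathbb C$, we have $\|T(z)\|_{L^2\to L^2}\le\Lambda(z)$ and
\begin{equation}\label{decay}
\|T_{n+1}(z)-T_n(z)\|_{L^2\to L^2}\le\Lambda(z)(n+1)^2\kappa^n .
\end{equation}
\end{prop}

\begin{proof}
For $x\ge0$ we have $\sum_{j\in\mathbb Z}(1-e^{-2^jx})e^{-2^{j-n}x}\ls n+1$. The spectral theorem and \eqref{stein} therefore give $\|(P_{j-n}f)_j\|_\cS\ls\sqrt{n+1}\,\|f\|$. In particular \eqref{I} bounds $T_0(z)$.

Write $k=j-n-1$, and note that $P_k-P_{k+1}=\Omega_k^2P_k$. By antisymmetry,
$$\la(T_{n+1}-T_n)f,g\ra=\sum_j\la\Omega_kS_{t_j}P_kf,\Omega_kP_kg\ra-\sum_j\la\Omega_kP_kf,\Omega_kS_{t_j}P_{k+1}g\ra .$$
Since $\sum_k\|\Omega_kP_kg\|^2\le\sum_k\la(P_k-P_{k+1})g,\bar g\ra\le\|g\|^2$, estimate \eqref{II} gives \eqref{decay}. Summing over $n$ bounds $T(z)$.
\end{proof}

\section{Estimates on $L^p$}\label{s5}

Estimate \eqref{I} holds for all sequences, and not only for those of the form $P_jf$. We now apply it to nonlinear functions of $(P_jf,P_jg)$.

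Let $p>2$, $q=p/(p-1)$ and $\alpha=1-2/p=2/q-1$. On $\R^2$ consider the dilations $Z=(z_1,z_2)\mapsto(r^{2/p}z_1,r^{2/q}z_2)$, $r>0$. Let $W$ be the function that equals $1$ on the unit circle and is homogeneous of degree $1$ for these dilations. It is smooth away from the origin, and
$$|z_1|\le W^{2/p},\qquad|z_2|\le W^{2/q},\qquad W^2\le C_p(|z_1|^p+|z_2|^q).$$
Let $\Phi$ denote any of the five functions
$$W,\qquad z_1W^\alpha,\qquad z_1W^{\alpha+i},\qquad z_2W^{-\alpha},\qquad z_2W^{-\alpha-i},$$
with $\Phi(0)=0$. Then $|\Phi|\le W$, and dilation by $r$ multiplies $\Phi$ by a constant of modulus $r$.

\begin{lem}\label{mazur}
Let $f,g\in L^1\cap L^\infty$ be real, and put $Z_k=(P_kf,P_kg)$. For $n\ge0$,
$$\big\|(\Phi(Z_{j-n}))_j\big\|_\cS^2\le C_p(n+1)^2\big(\|f\|_p^p+\|g\|_q^q\big).$$
\end{lem}

\begin{proof}
Let
$$B(Z)=|z_1|^p+|z_2|^q+\epsilon z_1^2W^{2\alpha}.$$
This function is homogeneous of degree $2$ and of class $C^1$ on $\R^2$, with $dB(0)=0$. We claim that for small $\epsilon=\epsilon(p)>0$ it is strongly convex near every point of the unit circle.

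The function $|z_2|^q$ is strongly convex on $[-2,2]$. At $(0,\pm1)$ the Hessian of $z_1^2W^{2\alpha}$ is ${\rm diag}(2,0)$, so it is at least ${\rm diag}(1,-1)$ in fixed neighbourhoods of these two points. This proves the claim there. On the rest of the circle $|z_1|$ is bounded below, so $|z_1|^p+|z_2|^q$ is uniformly strongly convex, while the Hessian of $z_1^2W^{2\alpha}$ is bounded. The claim follows.

By dilation, $B$ is strongly convex near every $Z\ne0$. Being $C^1$, it is strictly convex on $\R^2$. Thus
$$\mathcal D(Z',Z):=B(Z')-B(Z)-dB(Z)(Z'-Z)$$
is continuous, and positive for $Z'\ne Z$. We deduce that
\begin{equation}\label{breg}
|\Phi(Z')-\Phi(Z)|^2\le C_p\,\mathcal D(Z',Z).
\end{equation}
Indeed, by homogeneity it suffices to consider the compact set $\max(W(Z),W(Z'))=1$. Near the diagonal we use strong convexity and the smoothness of $\Phi$. Away from it, $\mathcal D$ is bounded below.

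Adjoin to $X$ a point $\partial$ at which all functions vanish. Extend $p_{t_k^2}(x,dy)\mu(dx)$ to a symmetric measure $\pi_k$ by putting the mass $(1-P_k1)\mu$ on each of $X\times\{\partial\}$ and $\{\partial\}\times X$. Both marginals of $\pi_k$ equal $\mu$ on $X$. Since $Z_{k+1}=P_kZ_k$, the linear term of $\mathcal D$ integrates to zero, and
$$\iint\mathcal D(Z_k(y),Z_{k+1}(x))\,d\pi_k=\int B(Z_k)-\int B(Z_{k+1}).$$
Write $\Phi_k=\Phi(Z_k)$ and
$$\ell_k^2:=\iint|\Phi_k(y)-\Phi_{k+1}(x)|^2d\pi_k=\|\Omega_{k+1}\Phi_k\|^2+\|P_k\Phi_k-\Phi_{k+1}\|^2 .$$
By \eqref{breg} and telescoping, $\sum_{k\in\mathbb Z}\ell_k^2\le C_p(\|f\|_p^p+\|g\|_q^q)$. We have $\|\Omega_k\Phi_k\|\le\ell_k$ and $\|\Phi_k-\Phi_{k+1}\|\le2\ell_k$, and hence $\|\Omega_j\Phi_{j-n}\|\le2\sum_{k=j-n}^j\ell_k$. This bounds the two sums in the $\cS$ norm. The maximal term is bounded by $|\Phi|\le W$ and \eqref{stein} in $L^p$ and $L^q$.
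\end{proof}

\begin{prop}\label{Lp}
For real $z$ and $1<p<\infty$, $\|T(z)\|_{L^p\to L^p}\le C_p\Lambda(z)$.
\end{prop}

\begin{proof}
By antisymmetry and Proposition \ref{L2}, we may assume $p>2$. For $Z,Z'\in\R^2$, with $W=W(Z)$ and $W'=W(Z')$, we claim that
\begin{equation}\label{subst}
\Big|z_1'z_2-(1-i\alpha)(z_1'W'^{\alpha})(z_2W^{-\alpha})-i\alpha(z_1'W'^{\alpha+i})(z_2W^{-\alpha-i})\Big|\le C_p|W-W'|^2 .
\end{equation}
If $r=W'/W\in[\frac12,2]$, this holds because $1-(1-i\alpha)r^\alpha-i\alpha r^{\alpha+i}$ has a double zero at $r=1$. Otherwise each of the three products is at most $\max(W,W')^2\le4|W-W'|^2$ in modulus.

Let $f,g\in L^1\cap L^\infty$ be real with $\|f\|_p=\|g\|_q=1$. Insert $Z=Z_{j-n}(x)$ and $Z'=Z_{j-n}(y)$ in \eqref{subst}, integrate against the kernel of $S_{t_j}(z)$, and sum over $j$. The first product gives $\la T_n(z)f,g\ra$. The other two give sums of the form \eqref{I}, for sequences controlled by Lemma \ref{mazur}. As $z$ is real, the kernel is dominated by $\pi_j$, so the total error is at most
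$$C_p\sum_j\iint|W(Z_{j-n}(x))-W(Z_{j-n}(y))|^2d\pi_j=2C_p\sum_j\|\Omega_jW(Z_{j-n})\|^2 .$$
Lemma \ref{mazur} controls this too. Hence $\|T_n(z)\|_{L^p\to L^p}\le C_p\Lambda(z)(n+1)^2$ for every $p>2$.

Interpolate the resulting bound for $T_{n+1}(z)-T_n(z)$ on $L^{2p}$ with \eqref{decay}. This gives
$$\|T_{n+1}(z)-T_n(z)\|_{L^p\to L^p}\le C_p\Lambda(z)(n+1)^2\kappa^{c_pn},$$
which is summable in $n$.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2} and of the Corollaries}\label{s6}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $b\in\Lip$ with $\|\nabla b\|_\infty\le1$, and put $T^{\varepsilon,R}(z)=\int_\varepsilon^RS_t(z)\,dt/t$. Then
$$T^{\varepsilon,R}(z)=\int_\varepsilon^{\sqrt2\,\varepsilon}\sum_{j\ge0:\ t_j<R}S_{t_j}(z)\,\frac{dt_0}{t_0}.$$
By Propositions \ref{L2} and \ref{Lp}, there is an absolute constant $C_0\in\mathbb N$ such that
\begin{equation}\label{sine}
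\|T^{\varepsilon,R}(z)\|_{L^2\to L^2}\le C_0(1+|z|)^{C_0}e^{C_0\eta^2},\qquad\|T^{\varepsilon,R}(\xi)\|_{L^p\to L^p}\le C_p(1+|\xi|)^{C_0}
\end{equation}
for all $z=\xi+i\eta$. Set $N=C_0+2$.

We next check that $T^{\varepsilon,R}(\xi)$ converges weakly. Antisymmetry and $|\sin|\le1$ give the first of the bounds
$$|\la S_t(\xi)f,g\ra|\le t\big(\|\nabla f\|\|g\|+\|f\|\|\nabla g\|\big),\qquad|\la S_t(\xi)f,Lh\ra|\le\frac{1+|\xi|}t\|f\|\|\nabla h\| .$$
The second follows by differentiating $U_t(\xi)f=e^{-i\xi b/t}e^{-t^2L}e^{i\xi b/t}f$. Hence $\int_0^\infty|\la S_t(\xi)f,g\ra|\,dt/t$ is finite for $f,g$ in the dense subspace $\ker L+\{Lh:h\in{\rm Dom}(L\circ L)\}$. By \eqref{sine} and density, $T^{\varepsilon,R}(\xi)$ converges weakly on $L^2$, and then on every $L^p$.

For (b), write $F(s)=i(2\pi)^{-m}\int\widehat F(\xi)\sin(\xi\cdot s)\,d\xi$. Apply \eqref{sine} to the symbol $\xi\cdot b/z$ at the real frequency $z=1+\|\nabla(\xi\cdot b)\|_\infty$, and integrate in $\xi$. Weak convergence follows by dominated convergence.

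For (a), use the integer translates of a fixed smooth bump function to write $F=\sum_{k\in\mathbb Z}F_k$, with $F_k$ supported in $[k-1,k+1]$. Consider first the positive operator obtained by restricting $p_{t^2}(x,dy)$ to the set where $|(b(x)-b(y))/t-k|\le1$. It is a contraction on $L^1$ and $L^\infty$. Comparison with $U_t(ik/2)$ shows that its norm on $L^2$ is at most $e^{-k^2/4+|k|/2}$. By interpolation, the integral defining $T^{\varepsilon,R}_{F,b}f$ converges absolutely a.e. for $f\in L^p$, provided the constant $c_p$ in the theorem is small enough.

Thus $T^{\varepsilon,R}_{F,b}=\sum_kT^{(k)}$, where $T^{(k)}$ is the operator associated with the odd part of $F_k$. For each $\eta\in\R$, Fourier inversion gives
$$T^{(k)}=\frac i{2\pi}\int_\R\widehat{F_k}(z)\,T^{\varepsilon,R}(z)\,d\xi,\qquad|\widehat{F_k}(z)|\ls\|F_k\|_{C^N}(1+|z|)^{-N}e^{\eta k+|\eta|}.$$
Taking $\eta=-k/(2C_0)$ and then $\eta=0$ in \eqref{sine}, we get
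$$\|T^{(k)}\|_{L^2\to L^2}\ls e^{-k^2/(8C_0)}\|F_k\|_{C^N},\qquad\|T^{(k)}\|_{L^r\to L^r}\le C_r\|F_k\|_{C^N}\quad(1<r<\infty).$$
Interpolation gives $\|T^{(k)}\|_{L^p\to L^p}\le C_pe^{-2c_pk^2}\|F_k\|_{C^N}$ for a sufficiently small $c_p$. Summing over $k$ proves (a). The series converges in norm, uniformly in $\varepsilon$ and $R$, and each term converges weakly by its representation with $\eta=0$. Hence the weak limit exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
(a) $\Rightarrow$ (b): Let $b\in\Lip$, bounded or not. By homogeneity we may assume $\|\nabla b\|_\infty\le1$. For $g\in V={\rm Dom}(\sqrt L)$, the spectral theorem gives
$$\sqrt Lg=\frac1{\sqrt\pi}\int_0^\infty(g-e^{-t^2L}g)\,\frac{dt}{t^2}$$
as an improper integral in $L^2$. Consequently $[\sqrt L,b]=\pi^{-1/2}T_{F,b}$ with $F(s)=s$, and Theorem \ref{thm2}(a) gives the upper bound.

(b) $\Rightarrow$ (a): Let $K$ be the norm of the commutator on $L^p$. By antisymmetry and interpolation, its norm on $L^2$ is at most $K$. The space $V\cap L^1\cap L^\infty$ is dense in $V$, as it contains $e^{-tL}(L^1\cap L^\infty)$ for all $t>0$. Since $\sqrt L$ is self-adjoint, it follows that $bV\subset V$ and $\|\sqrt L(bu)-b\sqrt Lu\|\le K\|u\|$. Multiplication by $b$ is thus bounded on $V$. Duhamel's formula gives $\|[\sqrt L,e^{isb}]\|_{L^2\to L^2}\le K|s|$, so
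\begin{equation}\label{conv}
\|\nabla(e^{isb}u)\|\le\|\nabla u\|+K|s|\,\|u\|,\qquad u\in V,\ s\in\R .
\end{equation}

Choose $v\in V_b$ with $v>0$ a.e. One can take a rapidly convergent positive combination of the functions $\min(|v_k|,1)$, where $\{v_k\}\subset V$ is dense in real $L^2$. Put $A=(\nabla(bv)-b\nabla v)/v$. For $u\in V_b$, the Leibniz rule applied to $(bu)v=u(bv)$ gives $\nabla(bu)=b\nabla u+uA$. By density this holds for all $u\in V$. Summing the exponential series, we obtain
$$\nabla(e^{isb}u)=e^{isb}(\nabla u+isuA).$$
Letting $s\to\infty$ in \eqref{conv} yields $\|uA\|\le K\|u\|$ for all $u\in V$. Hence $|A|\le K$ a.e., and $b\in\Lip$ with $\nabla b=A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $L=\tbz$ and $g\in C_c^\infty(\R_+)$. For $h\in L^2$ and $w\in V$ we have $\la R_{\tbz}h,w'\ra=\la h,\sqrt Lw\ra$. Since $bg'=(bg)'-b'g$,
$$\la[b,R_{\tbz}]f,g'\ra=-\la[\sqrt L,b]f,g\ra-\la b'R_{\tbz}f,g\ra .$$
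In the sense of distributions this says that
$$\Big(\frac d{dx}+\frac{2\lambda}x\Big)[b,R_{\tbz}]f=[\sqrt L,b]f+b'R_{\tbz}f .$$
Now apply Theorem \ref{thm1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $\Sigma$ be the graph of $b$, with upward unit normal $\nu$. Let $f\in L^2(\Sigma)$ be real with compact support. We use the following classical facts \cite{CMM,Ve} only qualitatively. The principal value $R_\Sigma f$ exists in $L^2$ and defines a bounded operator. Above $\Sigma$, the same integral is the gradient $Y$ of a harmonic function. Its nontangential maximal function is in $L^2$, and its boundary values are $Y=R_\Sigma f+\frac12f\nu$.

The field $|Y|^2e_{n+1}-2Y_{n+1}Y$ is divergence free and is $O(|Z|^{-2n})$ at infinity. This gives the Rellich identity
$$\int_\Sigma|Y|^2\nu_{n+1}\,dS=2\int_\Sigma(Y\cdot\nu)Y_{n+1}\,dS .$$
As $\nu_{n+1}\ge(1+K)^{-1}$, we get $\|Y\|_{L^2(\Sigma)}\le2(1+K)\|Y_{n+1}\|_{L^2(\Sigma)}$.

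Take $L=-\Delta$ on $\R^n$ and $F$ as in \eqref{layer}. Integrating the Gaussian kernel in $t$ shows that $T_{F,b}$ has the kernel
$$k(x,y)=\frac1{|\mathbb S^n|}\,\frac{b(x)-b(y)}{(|x-y|^2+|b(x)-b(y)|^2)^{(n+1)/2}} .$$
On $C_c^1\times C_c^1$, both $T_{F,b}$ and the principal value operator with this kernel are given by the absolutely convergent form $\frac12\iint k(x,y)(u(y)v(x)-u(x)v(y))\,dx\,dy$. So they coincide. In graph coordinates, the last component of $R_\Sigma f$ is therefore $T_{F,b}\big(f\sqrt{1+|\nabla b|^2}\big)$. Theorem \ref{thm2}(b) gives $\|Y_{n+1}\|_{L^2(\Sigma)}\ls(1+K)^{N+1}\|f\|_{L^2(\Sigma)}$, and the corollary follows.
\end{proof}

\end{document}
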